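\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=30mm,right=30mm,top=28mm,bottom=29mm,headsep=20pt]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rank}{rank}
\newcommand{\av}[1]{\left\langle #1\right\rangle_M}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}

\title[The asymptotic second gap]
{An asymptotic second gap theorem\\
for embedded minimal hypersurfaces with\\
constant scalar curvature in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

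\begin{abstract}
The second gap conjecture states that a closed minimal hypersurface $M^n$ of
the unit sphere with constant $S=|h|^2>n$ satisfies $S\geq2n$. We prove its
asymptotic form for embedded hypersurfaces: for every $\varepsilon>0$ and all
sufficiently large $n$, one has $S>(2-\varepsilon)n$. Nothing is assumed about
the cubic trace or the individual principal curvatures. The main step is the
estimate $\Lambda_1<S-n+o(n)$ for the first eigenvalue of the Laplacian, which
holds for immersed hypersurfaces with bounded volume ratio. The gap follows
from this estimate and R.~Chen's recent theorem that $\Lambda_1=n$ for embedded
minimal hypersurfaces with constant scalar curvature. The proof treats the
shape operator as a matrix-valued function, and uses a logarithmic Sobolev
inequality to confine the unit normal, up to a small error, to a subspace of
bounded dimension.
\end{abstract}

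\maketitle

\section{Introduction and main results}
\label{sec:1}

Consider a minimal immersion $F:M^n\to\Sph^{n+1}(1)$, $n\geq2$, where $M$ is
connected and closed, that is, compact without boundary. We assume that there
is a global unit normal $\nu$, which is automatic when $F$ is an embedding. We
write $h$ for the second fundamental form, $A$ for the shape operator, and
$\lambda_1,\ldots,\lambda_n$ for its eigenvalues, and we put
\begin{equation}
 S=\tr(A^2),\qquad f_r=\tr(A^r).
 \label{eq:1.1}
\end{equation}
The scalar curvature equals $n(n-1)-S$.

Suppose that $S$ is constant. By the theorems of Simons \cite{Simons},
Chern--do Carmo--Kobayashi \cite{CdCK} and Lawson \cite{Lawson}, if $S\leq n$,
then either $S=0$ and the image is an equator, or $S=n$ and the image is
congruent to a Clifford hypersurface
\begin{equation}
 \Sph^m\bigl(\sqrt{m/n}\bigr)\times\Sph^{n-m}\bigl(\sqrt{(n-m)/n}\bigr),
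 \qquad 1\leq m\leq n-1.
 \label{eq:1.2}
\end{equation}
Chern conjectured that the possible values of $S$ are discrete in each
dimension. The next value realized by an isoparametric hypersurface is $2n$,
and the second gap conjecture is the implication
\begin{equation}
 S>n\quad\Longrightarrow\quad S\geq2n.
 \label{eq:1.3}
\end{equation}
Peng and Terng \cite{PT} proved \eqref{eq:1.3} for $n=3$ and found a gap of
size $1/(12n)$ in general. For $n\geq4$, the lower bound for $S/n$ has since
been raised to $4/3$ by Yang--Cheng \cite{YC}, to $10/7$ by Suh--Yang
\cite{SY}, to $85/59$ by Chen \cite{Chen1}, to $3/2$ by Cheng--Li--Wei--Yin
\cite{CLWY}, and to $8/5$ by Li--Xu--Xu--Zhao \cite{LXXZ}. All of these results
come from estimating $|\nabla^2h|^2$ against moments of the principal
curvatures.

The constant $2$ has been reached under additional hypotheses on $f_3$. In
particular, Guan \cite{Guan} proved \eqref{eq:1.3} when $f_3$ is constant. We
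show that for embedded hypersurfaces the constant $2$ is reached
asymptotically, with no such hypothesis.

\begin{theorem}[Asymptotic second gap]\label{thm:1.1}
Let $0<\varepsilon<1$, and let
\begin{equation}
 n\geq n_0(\varepsilon):=\exp\bigl(9\,(1720/\varepsilon)^{72/\varepsilon}\bigr).
 \label{eq:1.4}
\end{equation}
Let $M^n\subset\Sph^{n+1}(1)$ be a closed connected embedded minimal
hypersurface with constant $S$. If $S>n$, then
\begin{equation}
 S>(2-\varepsilon)n.
 \label{eq:1.5}
\end{equation}
Hence, if $S\leq(2-\varepsilon)n$, then $M$ is an equator or is congruent to
one of the Clifford hypersurfaces \eqref{eq:1.2}.
\end{theorem}

In terms of $n$ alone, Theorem~\ref{thm:1.1} gives
\[
 S>n\quad\Longrightarrow\quad
 \frac Sn\geq2-O\!\left(\frac{\log\log\log n}{\log\log n}\right).
\]
This falls short of \eqref{eq:1.3} in two respects: there is an error term, and
embeddedness is assumed.

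Theorem~\ref{thm:1.1} is deduced from an inequality for immersed hypersurfaces.
Let $\Lambda_1$ be the first positive eigenvalue of the Laplacian of $M$. Define
the volume ratio and the average of a function $u$ by
\begin{equation}
 v=\frac{\Vol(M)}{\Vol(\Sph^n)},\qquad
 \av{u}=\frac1{\Vol(M)}\int_Mu.
 \label{eq:1.6}
\end{equation}

\begin{theorem}[First eigenvalue estimate]\label{thm:1.2}
Let $F:M^n\to\Sph^{n+1}(1)$, $n\geq2$, be a closed connected two-sided minimal
immersion with constant $S>n$. Suppose that
\begin{equation}
 \Lambda_1\geq S-n+2+\delta S
 \label{eq:1.7}
\end{equation}
for some $0<\delta\leq1$. Then
\begin{equation}
 n<\exp(9\beta^3),\qquad\text{where}\quad
 \beta=\max\bigl\{(430/\delta)^{6/\delta},\ \log(4v)\bigr\}.
 \label{eq:1.8}
\end{equation}
In particular, given $\varepsilon>0$ and an upper bound for $v$, one has
$\Lambda_1<S-n+\varepsilon n$ in all sufficiently large dimensions.
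\end{theorem}

Theorem~\ref{thm:1.2} connects the second gap with Yau's conjecture that
$\Lambda_1=n$ for embedded minimal hypersurfaces. Chen \cite{Chen2} has recently
proved that conjecture when $S$ is constant. His result, restated as
Theorem~\ref{thm:5.2}, is an essential input to Theorem~\ref{thm:1.1}. It is
not used in Theorem~\ref{thm:1.2}.

The proof of Theorem~\ref{thm:1.2} requires no estimate for $|\nabla^2h|^2$. We
regard $A$ as a function with values in the symmetric matrices on $\R^{n+2}$.
It satisfies an eigenfunction equation with eigenvalue $S-n+2$, up to a term of
bounded normalized trace norm. Under \eqref{eq:1.7}, this forces most of $S$ to
be carried, on average, by a bounded number of principal curvatures. An entropy
argument then shows that $\nu$ is close in $L^2$ to a fixed subspace of bounded
dimension. The trace of $A$ over this subspace is a nonzero approximate
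eigenfunction with eigenvalue $S-n+2$, which contradicts \eqref{eq:1.7}.

This partial trace is modelled on the mean curvature of a self-shrinker, which
is an eigenfunction of the stability operator \cite{CM}. We show that it is
nonzero by means of the Cheng--Yau operator \cite{CY} and the commutation
formula of Peng--Terng \cite{PT}. The logarithmic Sobolev inequality is
Brendle's \cite{Brendle}. Bounding mutual information by Fisher information
through such an inequality is a known device in statistics \cite{ALPC}; here it
is applied to a Gaussian family whose covariance is built from $A$. The volume
bound for embedded hypersurfaces rests on Howard's rolling theorem
\cite{Howard}, which was applied to the first eigenvalue in \cite{DSS}.

Section~\ref{sec:2} derives the matrix identities, and Section~\ref{sec:3}
draws two consequences from \eqref{eq:1.7}. Theorem~\ref{thm:1.2} is proved in
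Section~\ref{sec:4} and Theorem~\ref{thm:1.1} in Section~\ref{sec:5}.

\section{Preliminaries and matrix identities}
\label{sec:2}

Throughout Sections~\ref{sec:2}--\ref{sec:4}, $S>n$ is constant.

\subsection{Conventions and curvature formulas}
Our Laplacian is $\Delta=\operatorname{div}\nabla$. We write
$h_{ijk}=(\nabla_kh)_{ij}$ and $h_{ijkl}=(\nabla_l\nabla_kh)_{ij}$. Pointwise
formulas are written in a local orthonormal frame $e_1,\ldots,e_n$ which, at
the point in question, satisfies $h_{ij}=\lambda_i\delta_{ij}$ and
$\nabla e_i=0$.

The tensor $h_{ijk}$ is symmetric by the Codazzi equation. The Gauss equation
and the Ricci identity give
\begin{equation}
 h_{ijkk}=h_{kkij}+(\lambda_i-\lambda_k)(1+\lambda_i\lambda_k)\delta_{ij}
 \qquad\text{(no summation)}.
 \label{eq:2.1}
\end{equation}
Differentiating $\tr A=0$ and $\tr A^2=S$, we obtain
\begin{equation}
 \sum_kh_{kkj}=\sum_k\lambda_kh_{kkj}=0,\qquad
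 \sum_kh_{kkij}=0,\qquad
 \sum_k\lambda_kh_{kkij}=-R_{ij},
 \label{eq:2.2}
\end{equation}
where $R_{ij}=\sum_{k,l}h_{ikl}h_{jkl}$ is positive semidefinite. Summing
\eqref{eq:2.1} over $k$, first with weight $1$ and then with weight
$\lambda_k$, yields
\begin{align}
 \sum_kh_{ijkk}&=(n-S)h_{ij},\label{eq:2.3}\\
 \sum_k\lambda_kh_{ijkk}&=(S\lambda_i^2-f_3\lambda_i-S)\delta_{ij}-R_{ij}.
 \label{eq:2.4}
\end{align}
The first formula is Simons' equation. The trace of the second gives
\begin{equation}
 \tr R=|\nabla h|^2=S(S-n).
 \label{eq:2.5}
\end{equation}
Put $\xi=\nabla f_3/3$, so that $\xi_j=\sum_k\lambda_k^2h_{kkj}$. We shall use
the elementary bounds
\begin{equation}
 |f_3|\leq\sum_i|\lambda_i|^3\leq S^{3/2},\qquad f_4\leq S^2,\qquad
 |\xi|^2\leq f_4|\nabla h|^2\leq S^4.
 \label{eq:2.6}
\end{equation}
For a function $u$, set $\square u=\sum_{k,l}h_{kl}\nabla_k\nabla_lu$. Since
$\operatorname{div}A=0$, we have $\square u=\operatorname{div}(A\nabla u)$, and
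so $\av{\square u}=0$.

\subsection{The shape operator as a matrix-valued function}
Let $x:M\to\R^{n+2}$ be the position vector. We identify each symmetric
endomorphism of $TM$ with the symmetric matrix on $\R^{n+2}$ obtained by
extending it by zero on the span of $x$ and $\nu$. The identity of $TM$
becomes the tangential projection $P$. For vectors $a,b$ we write
$a\odot b=a\otimes b+b\otimes a$. The Hilbert--Schmidt, operator and trace
norms of a matrix $B$ are denoted by $|B|$, $\|B\|_{\mathrm{op}}$ and
$\|B\|_{\mathrm{tr}}$.

On functions with values in vectors or matrices, the derivative $\partial_k$
along $e_k$ and the operators $\Delta$ and $\square$ act \emph{componentwise}.
Thus
\begin{equation}
 \partial_kx=e_k,\qquad \partial_k\nu=-Ae_k,\qquad
 \partial_ke_j=\nabla_ke_j+h_{jk}\nu-\delta_{jk}x,
 \label{eq:2.7}
\end{equation}
and $\Delta x=-nx$, $\Delta\nu=-S\nu$. In particular, $\Lambda_1\leq n$.

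\begin{lemma}[Averages]\label{lem:2.1}
Let $N=\av{\nu\otimes\nu}$. Then $N\geq0$, $\tr N=1$, and
\begin{equation}
 \av{A}=0,\qquad \av{A^2}=SN.
 \label{eq:2.8}
\end{equation}
\end{lemma}
\begin{proof}
The product rule gives
\[
 \Delta(x\otimes\nu)=-(n+S)\,x\otimes\nu-2A,\qquad
 \Delta(\nu\otimes\nu)=-2S\,\nu\otimes\nu+2A^2.
\]
The components of $x$ and of $\nu$ are eigenfunctions for the distinct
eigenvalues $n$ and $S$, so $\av{x\otimes\nu}=0$. Averaging the two formulas
proves \eqref{eq:2.8}.
\end{proof}

\begin{lemma}[Matrix identities]\label{lem:2.2}
Define the trace-free matrices
\begin{align}
 \Psi&=A^3-f_3\,\nu\otimes\nu+S\,x\odot\nu,\label{eq:2.9}\\
 \Omega&=\xi\odot\nu+f_4\,\nu\otimes\nu-f_3\,x\odot\nu+S\,x\otimes x-A^4-A^2.
 \label{eq:2.10}
\end{align}
Then
\begin{align}
 -\Delta A&=(S-n+2)A+2\Psi,\label{eq:2.11}\\
 \square A+f_3A&=SA^2-SP-R+2\Omega,\label{eq:2.12}\\
 \sum_k|\partial_kA|^2&\leq3S^2.\label{eq:2.13}
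\end{align}
\end{lemma}
\begin{proof}
For a symmetric tensor field $B$ on $M$, \eqref{eq:2.7} gives
\[
 \partial_kB=\nabla_kB+(BAe_k)\odot\nu-(Be_k)\odot x.
\]
In particular,
\begin{equation}
 \partial_kA=\nabla_kh+(A^2e_k)\odot\nu-(Ae_k)\odot x.
 \label{eq:2.14}
\end{equation}
The three terms are mutually orthogonal. Hence
$\sum_k|\partial_kA|^2=S(S-n)+2f_4+2S$, and \eqref{eq:2.13} follows from
\eqref{eq:2.6} and $n\geq2$.

Differentiate \eqref{eq:2.14} along $e_k$. The tangential parts of
$\partial_k(Ae_k)$ and $\partial_k(A^2e_k)$ are $\sum_jh_{kkj}e_j$ and
$\sum_j(\lambda_j+\lambda_k)h_{kkj}e_j$, respectively. We find
\begin{equation}
\begin{aligned}
 \partial_k\partial_kA={}&\nabla_k\nabla_kh
 +\sum_j(2\lambda_k+\lambda_j)h_{kkj}\,e_j\odot\nu
 -2\sum_jh_{kkj}\,e_j\odot x\\
 &+2\lambda_k^3\,\nu\otimes\nu-2\lambda_k^2\,x\odot\nu
 +2\lambda_k\,x\otimes x-2(\lambda_k^3+\lambda_k)\,e_k\otimes e_k.
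\end{aligned}
\label{eq:2.15}
\end{equation}
Sum over $k$. The terms containing $h_{kkj}$ vanish by \eqref{eq:2.2}, and
\eqref{eq:2.3} gives \eqref{eq:2.11}. Next multiply \eqref{eq:2.15} by
$\lambda_k$ and sum over $k$. By \eqref{eq:2.2}, the terms containing $h_{kkj}$
reduce to $2\xi\odot\nu$, and \eqref{eq:2.4} gives \eqref{eq:2.12}.
\end{proof}

Two quantities will be compared below. Put $X=A/\sqrt S$ and
$\mu_i=\lambda_i/\sqrt S$, so that $|X|=1$. For $\beta\geq1$, define
\begin{equation}
 k_\beta=\sum_i\frac{\mu_i^2}{1+\beta\mu_i^2},\qquad K_\beta=\av{k_\beta}.
 \label{eq:2.16}
\end{equation}
This measures the share of $S$ carried by principal curvatures of size at most
about $\sqrt{S/\beta}$. For a constant orthogonal projection $\Pi$ of
$\R^{n+2}$, define
\begin{equation}
 \Pi^\perp=I-\Pi,\qquad W=\Pi^\perp\nu,\qquad
 \eta(\Pi)=\av{|W|^2}=\tr(\Pi^\perp N)\in[0,1].
 \label{eq:2.17}
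\end{equation}
This measures how far the normal is from lying in the range of $\Pi$.

\section{Estimates from the first eigenvalue}
\label{sec:3}

In this section we assume \eqref{eq:1.7}, and we write $\tau=S-n+2$. Since
$\Lambda_1\leq n$, we have
\begin{equation}
 0<\tau<S<2n,\qquad \Lambda_1-\tau\geq\delta S.
 \label{eq:3.1}
\end{equation}

\subsection{The small principal curvatures}

\begin{proposition}[Decay estimate]\label{prop:3.1}
For every $\beta\geq1$,
\begin{equation}
 K_\beta\leq9\beta^{-\delta/3}.
 \label{eq:3.2}
\end{equation}
\end{proposition}
\begin{proof}
Put $\theta=\tau/S\in(0,1)$ and $\widehat\Psi=\Psi/S^{3/2}$, and let
$T_s=e^{s\Delta/S}$ be the heat semigroup, acting componentwise. By
\eqref{eq:2.11},
\[
 \frac{d}{ds}\bigl(e^{\theta s}T_sX\bigr)=-2e^{\theta s}T_s\widehat\Psi.
\]
For every $s\geq0$ we therefore have $X=Y+Z$, where
\[
 Y=e^{\theta s}T_sX,\qquad Z=2\int_0^se^{\theta s'}T_{s'}\widehat\Psi\,ds'.
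\]
Each component of $X$ has mean zero by Lemma~\ref{lem:2.1}. Thus
\eqref{eq:3.1} gives
\begin{equation}
 \av{|Y|^2}\leq e^{2(\theta-\Lambda_1/S)s}\leq e^{-2\delta s}.
 \label{eq:3.3}
\end{equation}
Since $\|x\odot\nu\|_{\mathrm{tr}}=2$, \eqref{eq:2.6} shows that
$\|\widehat\Psi\|_{\mathrm{tr}}\leq4$ everywhere. The operator $T_{s'}$ averages
against probability measures, so it preserves this bound. Hence, at every
point,
\begin{equation}
 \|Z\|_{\mathrm{tr}}\leq8e^s.
 \label{eq:3.4}
\end{equation}

Now let $G=X(I+\beta X^2)^{-1}$. Then
\[
 \tr(XG)=k_\beta,\qquad |G|^2\leq k_\beta,\qquad
 \|G\|_{\mathrm{op}}\leq\frac1{2\sqrt\beta}.
\]
Pairing $X=Y+Z$ with $G$, we obtain
\[
 k_\beta\leq|Y|\sqrt{k_\beta}+\frac{\|Z\|_{\mathrm{tr}}}{2\sqrt\beta}
 \leq\frac12|Y|^2+\frac12k_\beta+\frac{4e^s}{\sqrt\beta}.
\]
By \eqref{eq:3.3}, it follows that
$K_\beta\leq e^{-2\delta s}+8e^s\beta^{-1/2}$. The choice $s=\frac16\log\beta$
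gives $K_\beta\leq\beta^{-\delta/3}+8\beta^{-1/3}$, which implies
\eqref{eq:3.2}.
\end{proof}

\subsection{Partial traces of the shape operator}

\begin{proposition}[Dispersion of the normal]\label{prop:3.2}
If $\Pi$ is a constant orthogonal projection of rank $r\leq n/2-2$, then
\begin{equation}
 \eta(\Pi)\geq\left(\frac{\delta}{76}\right)^2.
 \label{eq:3.5}
\end{equation}
\end{proposition}
\begin{proof}
Write $\eta=\eta(\Pi)$, and consider the functions
\[
 H=\tr(\Pi A),\qquad b=\tr(\Pi^\perp A^2)=\sum_i\lambda_i^2|\Pi^\perp e_i|^2.
\]
We have $0\leq b\leq S$, and Lemma~\ref{lem:2.1} gives
\begin{equation}
 \av{H}=0,\qquad \av{b}=S\eta,\qquad \av{b^2}\leq S^2\eta.
 \label{eq:3.6}
\end{equation}
We estimate $\av{f_3H}$ from both sides.

Since $\Psi$ is trace-free, \eqref{eq:2.11} gives
\begin{equation}
 (-\Delta-\tau)H=2\tr(\Pi\Psi)=-2\tr(\Pi^\perp\Psi).
 \label{eq:3.7}
\end{equation}
By \eqref{eq:2.6} and $|W|\leq1$,
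\[
 |\tr(\Pi^\perp\Psi)|\leq\sqrt S\,b+|f_3||W|^2+2S|W|
 \leq\sqrt S\,b+3S^{3/2}|W|.
\]
The root mean square of the right side is at most $4S^{3/2}\sqrt\eta$, by
\eqref{eq:3.6}. Multiply \eqref{eq:3.7} by $H$ and average. Since $H$ has mean
zero, \eqref{eq:3.1} yields
\[
 \delta S\av{H^2}\leq8S^{3/2}\sqrt\eta\,\av{H^2}^{1/2}.
\]
As $|f_3|\leq S^{3/2}$, we conclude that
\begin{equation}
 \av{f_3H}\leq\frac{8}{\delta}\,S^2\sqrt\eta.
 \label{eq:3.8}
\end{equation}

For the lower bound, take the trace of \eqref{eq:2.12} against $\Pi$. Since
$\Omega$ is trace-free,
\begin{equation}
 \square H+f_3H=S(S-b)-S\tr(\Pi P)-\tr(\Pi R)-2\tr(\Pi^\perp\Omega).
 \label{eq:3.9}
\end{equation}
Here $\tr(\Pi P)\leq r$. Also $\tr(\Pi R)\leq S(S-n)$, by \eqref{eq:2.5} and
$R\geq0$. The terms $-A^4$ and $-A^2$ in \eqref{eq:2.10} are negative
semidefinite, so \eqref{eq:2.6} gives
\[
 \tr(\Pi^\perp\Omega)\leq2\,\xi\cdot W+f_4|W|^2-2f_3\,x\cdot W+S|\Pi^\perp x|^2
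 \leq5S^2|W|+S.
\]
Inserting these bounds in \eqref{eq:3.9} gives
\[
 \square H+f_3H\geq S(n-r-2)-Sb-10S^2|W|.
\]
Average this inequality, using $\av{\square H}=0$, \eqref{eq:3.6} and
$\eta\leq\sqrt\eta$. The result is
\begin{equation}
 \av{f_3H}\geq S(n-r-2)-11S^2\sqrt\eta.
 \label{eq:3.10}
\end{equation}
Comparison of \eqref{eq:3.8} and \eqref{eq:3.10}, with $\delta\leq1$ and
$S<2n$, shows that
\[
 \frac n2\leq n-r-2\leq\frac{19}{\delta}\,S\sqrt\eta
 \leq\frac{38}{\delta}\,n\sqrt\eta.
\]
This is \eqref{eq:3.5}.
\end{proof}

\section{The entropy inequality and the first eigenvalue}
\label{sec:4}

\subsection{A logarithmic Sobolev inequality}
Brendle \cite[Theorem~1]{Brendle} proved the following inequality. If
$\Sigma^n$ is a closed submanifold of a Euclidean space of any dimension, with
mean curvature vector $\mathbf H$ (the trace of the second fundamental form),
and $\varphi$ is a positive smooth function on $\Sigma$, then
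\begin{equation}
\begin{aligned}
 &\int_\Sigma\varphi\Bigl(\log\varphi+n+\frac n2\log(4\pi)\Bigr)
 -\int_\Sigma\frac{|\nabla\varphi|^2}{\varphi}
 -\int_\Sigma\varphi|\mathbf H|^2\\
 &\qquad\leq\Bigl(\int_\Sigma\varphi\Bigr)\log\Bigl(\int_\Sigma\varphi\Bigr).
\end{aligned}
\label{eq:4.1}
\end{equation}
It also holds for immersions, since an immersion is a smooth limit of
embeddings into a larger Euclidean space.

\begin{lemma}[Entropy bound]\label{lem:4.1}
For every positive smooth function $\varphi$ on $M$,
\begin{equation}
 \av{\varphi\log\frac{\varphi}{\av{\varphi}}}
 \leq\frac1{2n}\av{\frac{|\nabla\varphi|^2}{\varphi}}+\log(2v)\av{\varphi}.
 \label{eq:4.2}
\end{equation}
\end{lemma}
\begin{proof}
Apply \eqref{eq:4.1} to the immersion $\sqrt{2n}\,x:M\to\R^{n+2}$. It has
$|\mathbf H|^2=n/2$ and volume $(2n)^{n/2}\Vol(M)$. After division by this
volume, we obtain \eqref{eq:4.2} with $2v$ replaced by
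\[
 \Bigl(\frac{n}{2\pi e}\Bigr)^{n/2}\Vol(M)
 =v\Bigl(\frac{n}{2\pi e}\Bigr)^{n/2}
 \frac{2\pi^{(n+1)/2}}{\Gamma\bigl(\frac{n+1}2\bigr)}.
\]
Stirling's bound $\Gamma(s)\geq\sqrt{2\pi}\,s^{s-1/2}e^{-s}$ shows that this
number is at most $v\sqrt{2e}\,(1+1/n)^{-n/2}\leq v\sqrt e<2v$.
\end{proof}

\subsection{Concentration of the normal}
The next proposition does not use \eqref{eq:1.7}. It shows that only the small
principal curvatures can spread the normal over many ambient directions.

\begin{proposition}[Concentration estimate]\label{prop:4.2}
Suppose that $n<S\leq2n$ and $\beta\geq\max\{1,\log(4v)\}$. Then there is a
constant orthogonal projection $\Pi$ such that
\begin{equation}
 \rank\Pi\leq\exp(8\beta^3),\qquad \eta(\Pi)\leq2K_\beta+\frac{14}{\beta}.
 \label{eq:4.3}
\end{equation}
\end{proposition}
\begin{proof}
Put $\sigma=\exp(-8\beta^3)$. Let $\Pi$ be the projection onto the sum of the
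eigenspaces of $N$ with eigenvalue greater than $\sigma$. Since $\tr N=1$, its
rank is at most $1/\sigma$. Moreover,
\begin{equation}
 \av{W\otimes W}=\Pi^\perp N\Pi^\perp\leq\sigma I.
 \label{eq:4.4}
\end{equation}

For $y\in M$, let $a\mapsto\varphi_a(y)$ be the Gaussian probability density on
$\R^{n+2}$ with mean $\beta\nu(y)$ and covariance matrix
\begin{equation}
 C(y)=I+\beta X(y)^2.
 \label{eq:4.5}
\end{equation}
For each $a$, the function $\varphi_a$ is smooth and positive on $M$. Define
\[
 \rho(a)=\av{\varphi_a},\qquad
 \mathcal I=\int_{\R^{n+2}}\av{\varphi_a\log\frac{\varphi_a}{\rho(a)}}da.
\]
Then $\rho$ is a probability density. All integrals in $a$ converge
absolutely, because the means and covariances range over compact sets. We
bound $\mathcal I$ from above and from below.

\emph{The upper bound.} Fix a point of $M$ and write $a=\beta\nu+C^{1/2}z$, so
that $z$ is a standard Gaussian vector when $a$ has density $\varphi_a$. With
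$B_k=C^{-1/2}(\partial_kC)C^{-1/2}$, differentiation at fixed $a$ gives
\[
 \partial_k\log\varphi_a
 =\beta\,(C^{-1/2}\partial_k\nu)\cdot z+\frac12\bigl(z\cdot B_kz-\tr B_k\bigr).
\]
The linear and quadratic terms have mean zero and are uncorrelated. Hence
\begin{equation}
 \int_{\R^{n+2}}\frac{|\nabla\varphi_a|^2}{\varphi_a}\,da
 =\beta^2\sum_k|C^{-1/2}\partial_k\nu|^2+\frac12\sum_k|B_k|^2.
 \label{eq:4.6}
\end{equation}
Since $\partial_k\nu=-\lambda_ke_k$ and $Ce_k=(1+\beta\mu_k^2)e_k$, the first
term on the right equals $\beta^2Sk_\beta$. For the second term, observe that
\[
 \partial_kC=\beta\bigl(X\,\partial_kX+(\partial_kX)X\bigr),\qquad
 \|C^{-1/2}X\|_{\mathrm{op}}\leq\beta^{-1/2},\qquad
 \|C^{-1/2}\|_{\mathrm{op}}\leq1.
\]
Thus $|B_k|\leq2\sqrt\beta\,|\partial_kX|$, and by \eqref{eq:2.13} the second
term is at most $6\beta S$. Now apply Lemma~\ref{lem:4.1} to each $\varphi_a$
and integrate in $a$. Since $S\leq2n$, we obtain
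\begin{equation}
 \mathcal I\leq\beta^2K_\beta+6\beta+\log(2v).
 \label{eq:4.7}
\end{equation}

\emph{The lower bound.} Define a function on $M$, depending on $a$, by
\[
 g_a=\beta\,a\cdot W-\frac{\beta^2}{2}|W|^2.
\]
The density $\varphi_a$ has mean $\beta\nu$, and $\nu\cdot W=|W|^2$. Therefore
\[
 \int_{\R^{n+2}}\av{\varphi_ag_a}\,da=\frac{\beta^2}{2}\,\eta(\Pi).
\]
Apply Jensen's inequality to $\log(e^{g_a}\rho(a)/\varphi_a)$, with respect to
the probability density $\varphi_a(y)/\Vol(M)$ on $M\times\R^{n+2}$. This gives
\begin{equation}
 \frac{\beta^2}{2}\,\eta(\Pi)-\mathcal I\leq\log\mathcal E,\qquad
 \mathcal E:=\int_{\R^{n+2}}\av{e^{g_a}}\rho(a)\,da.
 \label{eq:4.8}
\end{equation}
For $y,y'\in M$, the formula for the Laplace transform of a Gaussian density
and \eqref{eq:4.5} give
\[
 \int_{\R^{n+2}}e^{g_a(y)}\varphi_a(y')\,da=e^{u(y,y')},
\]
where
\[
 u(y,y')=\beta^2\,\nu(y')\cdot W(y)+\frac{\beta^3}{2}\,|X(y')W(y)|^2.
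\]
Hence $\mathcal E$ is the average of $e^u$ over $M\times M$. We have
$|u|\leq2\beta^3$ everywhere. For fixed $y'$, \eqref{eq:4.4} and $|X(y')|=1$
imply
\[
 \av{(\nu(y')\cdot W)^2}\leq\sigma,\qquad \av{|X(y')W|^2}\leq\sigma.
\]
The average of $|u|$ is therefore at most $2\beta^3\sqrt\sigma$. From
$e^u\leq1+|u|e^{|u|}$, it follows that
\[
 \mathcal E\leq1+2\beta^3e^{2\beta^3}\sqrt\sigma
 =1+2\beta^3e^{-2\beta^3}\leq2.
\]

Combining this with \eqref{eq:4.7} and \eqref{eq:4.8}, we obtain
\[
 \eta(\Pi)\leq2K_\beta+\frac{12}{\beta}+\frac{2\log(4v)}{\beta^2}
 \leq2K_\beta+\frac{14}{\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1.2}]
Assume \eqref{eq:1.7}, so that $S<2n$, and take $\beta$ as in \eqref{eq:1.8}.
Let $\Pi$ be the projection given by Proposition~\ref{prop:4.2}.
Proposition~\ref{prop:3.1} shows that
\[
 \eta(\Pi)\leq18\beta^{-\delta/3}+\frac{14}{\beta}\leq32\beta^{-\delta/3}
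 \leq32\left(\frac{\delta}{430}\right)^2<\left(\frac{\delta}{76}\right)^2,
\]
because $32\cdot76^2=184832<184900=430^2$. By Proposition~\ref{prop:3.2}, the
rank of $\Pi$ must exceed $n/2-2$. Hence
\[
 n<2\exp(8\beta^3)+4\leq\exp(9\beta^3),
\]
which is \eqref{eq:1.8}.

For the last assertion we may assume that $\varepsilon<1$. Suppose that
$\Lambda_1\geq S-n+\varepsilon n$ and $n\geq4/\varepsilon$. Then $S<2n$, and
\begin{equation}
 \varepsilon n\geq2+\frac{\varepsilon n}{2}\geq2+\frac{\varepsilon}{4}S.
 \label{eq:4.9}
\end{equation}
Thus \eqref{eq:1.7} holds with $\delta=\varepsilon/4$, and \eqref{eq:1.8}
bounds $n$ in terms of $\varepsilon$ and the upper bound for $v$.
\end{proof}

\section{Embedded hypersurfaces and the second gap}
\label{sec:5}

\subsection{A volume bound independent of the dimension}
The injectivity statement in the next proof is a case of Howard's theorem
\cite{Howard}; see also \cite{DSS}. We include the short argument.

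\begin{lemma}[Volume bound]\label{lem:5.1}
If $M^n\subset\Sph^{n+1}(1)$ is a closed connected embedded minimal
hypersurface with $S\leq2n$, then $v\leq11$.
\end{lemma}
\begin{proof}
Put $s_0=1/(4\sqrt n)$ and
\[
 E(y,s)=\cos s\;x(y)+\sin s\;\nu(y),\qquad y\in M,\quad |s|\leq s_0.
\]
In this range $|\tan s|\leq\sqrt2\,|s|$, so $S\tan^2s\leq1/4$ and
$|\lambda_i\tan s|\leq1/2$. For $|w|\leq1/2$ we have
$\log(1-w)\geq-w-w^2$. Since $\sum_i\lambda_i=0$, the Jacobian of $E$ satisfies
\begin{equation}
 \cos^ns\prod_i(1-\lambda_i\tan s)
 \geq\Bigl(1-\frac{ns^2}2\Bigr)e^{-S\tan^2s}
 \geq\frac{31}{32}\,e^{-1/4}>\frac12.
 \label{eq:5.1}
\end{equation}
In particular, $E$ is a local diffeomorphism. With respect to the normal
$\partial_sE$, the hypersurface $E(\cdot,s)$ has principal curvatures
\[
 \frac{\lambda_i+\tan s}{1-\lambda_i\tan s},
\]
which increase strictly with $s$. Their sum vanishes at $s=0$. For $s\neq0$,
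the mean curvature vector is therefore nonzero and points in the direction of
increasing $|s|$.

We claim that $E$ is injective on $M\times(-s_0,s_0)$. Since $M$ is embedded,
there is a largest $s_1\in(0,s_0]$ such that $E$ is injective on
$M\times(-s_1,s_1)$. Suppose that $s_1<s_0$. By compactness and local
injectivity, two distinct points of $M\times[-s_1,s_1]$ have the same image.
Both lie in $M\times\{\pm s_1\}$, because $E$ is an open map and is injective
on the interior. Small one-sided neighborhoods of these two points in
$M\times(-s_1,s_1)$ have disjoint images. The two boundary sheets are thus
tangent at the common point, and the two images lie on opposite sides.

In normal coordinates at that point, write the sheets as graphs $u_1\leq u_2$
over their common tangent plane, with one image below the graph of $u_1$ and
the other above the graph of $u_2$. The direction of the mean curvature
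vectors gives $\Delta u_1(0)>0>\Delta u_2(0)$. This is impossible, since
$u_2-u_1$ has a minimum at $0$. The claim follows.

By the claim and \eqref{eq:5.1}, $s_0\Vol(M)\leq\Vol(\Sph^{n+1})$. On the other
hand, $\cos s\leq e^{-s^2/2}$ for $|s|\leq\pi/2$, so
\[
 \Vol(\Sph^{n+1})=\Vol(\Sph^n)\int_{-\pi/2}^{\pi/2}\cos^ns\,ds
 \leq\sqrt{\frac{2\pi}{n}}\,\Vol(\Sph^n).
\]
Hence $v\leq4\sqrt{2\pi}<11$.
\end{proof}

\subsection{The second gap}
We use the following case of Yau's conjecture.

\begin{theorem}[Chen \cite{Chen2}]\label{thm:5.2}
If $M^n\subset\Sph^{n+1}(1)$ is a smooth closed connected embedded minimal
hypersurface with constant scalar curvature, then $\Lambda_1=n$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:1.1}]
Suppose that $n\geq n_0(\varepsilon)$ and $n<S\leq(2-\varepsilon)n$. By
Theorem~\ref{thm:5.2},
\[
 \Lambda_1=n\geq S-n+\varepsilon n.
\]
Since $n\geq4/\varepsilon$, \eqref{eq:4.9} shows that \eqref{eq:1.7} holds with
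$\delta=\varepsilon/4$. Lemma~\ref{lem:5.1} gives $\log(4v)<4$, so the number
$\beta$ in \eqref{eq:1.8} is $(1720/\varepsilon)^{24/\varepsilon}$.
Theorem~\ref{thm:1.2} now yields
\[
 n<\exp\bigl(9\,(1720/\varepsilon)^{72/\varepsilon}\bigr)=n_0(\varepsilon),
\]
a contradiction. This proves \eqref{eq:1.5}. The remaining assertion follows
from the classification for $S\leq n$ recalled in Section~\ref{sec:1}.
\end{proof}

\begin{remark}\label{rem:5.3}
Embeddedness enters only through the volume bound and the equality
$\Lambda_1=n$. Thus \eqref{eq:1.5} also holds, for $n\geq n_0(\varepsilon)$,
for every closed two-sided minimal immersion with constant $S>n$,
$\Lambda_1=n$ and $\log(4v)\leq(1720/\varepsilon)^{24/\varepsilon}$. If the
Choi--Wang bound $\Lambda_1\geq n/2$ \cite{CW} is used in place of
Theorem~\ref{thm:5.2}, the argument gives only $S>(3/2-\varepsilon)n$.
\end{remark}

\begin{remark}\label{rem:5.4}
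Cartan's minimal hypersurfaces with three principal curvatures satisfy
$\Lambda_1=n=S-n$. The exact inequality $\Lambda_1\leq S-n$ for constant $S>n$
would therefore be sharp, and it would give \eqref{eq:1.3} for embedded
hypersurfaces in every dimension. Our proof does not reach it, because
Propositions~\ref{prop:3.1} and~\ref{prop:3.2} degenerate as $\delta\to0$.
\end{remark}

\end{document}
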